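\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Undecidability for plane curves and projective surfaces]{Commutativity of Plane Curve Groups and Simple Connectivity of Projective Surfaces are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C\subset\CP^2$ be a reduced curve defined over $\Qb$. We show that no algorithm decides, from the equation of $C$, whether $\pi_1(\CP^2-C)$ is abelian. This remains true among curves whose Alexander modules are those of a nodal curve. We also show that no algorithm decides whether a smooth projective surface over $\Qb$ is simply connected, or whether two such surfaces are homeomorphic. The proof has two parts. Arrangements of complex geodesics in ball quotients reduce the word problem to the question of whether a line bundle has odd degree on some sphere. A discriminant complement then turns this parity into the collapse of a whole fundamental group.
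\end{abstract}

\tableofcontents

\section{Introduction}

The oldest question about the complement of a plane algebraic curve is whether its fundamental group is abelian. Zariski \cite{Za} raised it while studying algebraic functions with a given branch curve, and much of the later theory consists of criteria for answering it.

These criteria are of two kinds. The group is abelian if the curve is nodal (\cite{Fu}, \cite{De}), or more generally if its singularities are mild compared with its degree (\cite{No}). In the other direction, non-commutativity is usually detected by Alexander modules. Let $C$ be a reduced curve with $s$ components, let $\cU$ be the complement of $C$ and a generic line, and let $\cU^c$ be the infinite cyclic cover defined by the total linking number. Then $H_1(\cU^c;\Q)$ is a torsion $\Q[t,t^{-1}]$-module, and its order $\delta_1(t)$ equals $(t-1)^{s-1}$ when the group is abelian. Libgober \cite{Li1} showed that the degree and the local types of the singularities restrict $\delta_1(t)$. Maxim \cite{Ma} extended these restrictions to hypersurfaces of any dimension with arbitrary singularities. For later developments see \cite{Li2}.

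All these criteria can be checked by computation, and a presentation of the group can be computed as well. One may therefore hope for a complete criterion. The theorem of Adian and Rabin \cite{Ra} does not exclude one: it concerns arbitrary presentations, while the groups of smooth varieties are heavily restricted by Hodge theory. The same can be said of simple connectivity. It is undecidable for smooth $4$-manifolds (\cite{Mar}) and for singular projective varieties (see \cite{Si}, \cite{KK}), because every finitely presented group occurs there. For smooth projective varieties, the closest results we know are Toledo's groups that are not residually finite (\cite{To}) and the recent surfaces of Hu and Wu \cite{HW}, whose fundamental groups are infinite and have no non-trivial finite quotient. The latter show that finite covers cannot decide simple connectivity, but leave open whether some other method can.

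Our purpose is to prove that neither question has an algorithmic answer. Throughout, $G$ is a fixed finitely presented group with unsolvable word problem, and $w$ is a word in its generators.

The paper is organized as follows.

In Section 2, we fix conventions and describe two ways of imposing relations on the fundamental group of a hypersurface complement.

In Section 3, we call a pair $(Y,L)$, consisting of a smooth projective surface and a line bundle, \emph{odd} if $L$ has odd degree on some map $S^2\to Y$. We construct pairs $(Y_w,L_w)$ which are odd exactly when $w=1$ (see Proposition 3.1). Their fundamental groups always map onto a lattice in $PU(2,1)$, so they are far from trivial.

In Section 4, which is the core of the paper and is independent of Section 3, we remove this unwanted quotient. To any pair $(Y,L)$ we attach a quotient $\Lambda$ of the group of a discriminant complement, and we show that \emph{$\Lambda$ is trivial if and only if the pair is odd} (see Theorem 4.1). The group $\pi_1(Y)$ enters only through the coefficients of a representation of $\Lambda$.

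Section 5 contains the main theorems. The first concerns Zariski's question:

\begin{thm}(see Theorem 5.1)\newline
There is an algorithm which assigns to $w$ a reduced plane curve $C_w$ over $\Qb$, such that $\pi_1(\CP^2-C_w)$ is abelian if $w=1$, and has an infinite perfect quotient if $w\neq1$. Hence no algorithm decides whether the complement of a plane curve has abelian fundamental group.
\end{thm}

The second is its analogue for compact varieties:

\begin{thm}(see Theorem 5.2)\newline
There is an algorithm which assigns to $w$ a smooth projective surface $S_w$ over $\Qb$, such that $\pi_1(S_w)$ is trivial if $w=1$, and infinite if $w\ne1$. Hence no algorithm decides whether a smooth projective surface is simply connected, or whether its fundamental group is finite.
\end{thm}

As a consequence, Markov's theorem holds within algebraic geometry:

\begin{cor}(see Corollary 5.3)\newline
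No algorithm decides whether two smooth projective surfaces over $\Qb$ are homeomorphic.
\end{cor}

In Section 6, we show that all the curves $C_w$ have $\delta_1(t)=(t-1)^{s-1}$, and we apply Theorem 5.1 to Milnor fibers. Section 7 gives examples.

\emph{Note.} The curves $C_w$ are reducible. We do not know whether Theorem 5.1 holds for irreducible curves.

\emph{Note.} Several ideas are borrowed. Lemma 2.1 is in the spirit of the Cremona transformations of \cite{Ul}, and Lemma 2.2 is a form of a known trick (see \cite{Ko}). Encoding a word problem in a central involution follows Slofstra \cite{Sl}. Encoding Wirtinger relations by arcs in the plane follows Rudolph \cite{Ru} and Kulikov \cite{Ku}. Congruence covers are used to separate totally geodesic divisors as in \cite{GT} and \cite{ST}. Detecting discriminant groups by the monodromy of branched covers is due to Carlson and Toledo \cite{CT}. The braid relations imposed in Section 4 are modelled on the presentations of symplectic groups over $\mathbb{F}_3$ in \cite{As} and \cite{Wa}.

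\section{Hypersurface complements and orbifolds}

In this section we fix conventions and prove two general lemmas.

\subsection{Conventions}
A variety over $\Qb\subset\C$ is given by its equations. We use the following standard facts.

(E1) First-order statements about real algebraic numbers are decidable, and semi-algebraic sets can be triangulated effectively (\cite{BPR}). So one can compute a presentation of the fundamental group of such a set, and a word for any given semi-algebraic loop.

(E2) The homomorphisms, and the isomorphisms, between two finitely presented groups can be enumerated. So if a variety over $\Qb$ of a given kind is known to have a given fundamental group, then a search will find one. It is enough to know that a complex one exists, since a complex variety can be deformed to one over $\Qb$ without changing its topology. The same holds for pairs $(Y,L)$.

We write $\nc{\ }$ for normal closure, and $L^\times$ for the complement of the zero section in a line bundle $L$. We often use the fact that filling in a hypersurface of a complex manifold has the effect of killing its meridians.

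\subsection{Making loops central}
Let $W=\{f\neq0\}\subset\C^m$ be a hypersurface complement. An \emph{arc} in $W$ is a polynomial map $\gamma:\C\to\C^m$ with $f\circ\gamma\not\equiv0$. Its \emph{loop} $\mu_\gamma$ is the conjugacy class in $\pi_1(W)$ of the image of a small circle about $0$.

\begin{lemma}
Let $N\subset\pi=\pi_1(W)$ be the normal closure of the loops of finitely many arcs. Then $\pi/[\pi,N]$ is the fundamental group of the complement of a reduced projective plane curve.
\end{lemma}

\begin{proof}
Let $\gamma$ be one of the arcs, and let $k$ be the order of $f\circ\gamma$ at $0$. Set
$$F(x,\tau)=\tau^{-k}f\big(\gamma(\tau)+\tau^{k+1}x\big),\qquad W'=\{F\neq0\}\subset\C^{m+1}.$$
Then $F$ is a polynomial and $F(x,0)$ is a non-zero constant. The open set $\{\tau\neq0\}$ of $W'$ is isomorphic to $W\times\C^*$, and the meridian of $\{\tau=0\}$ is $(\mu_\gamma,1)$. Hence
$$\pi_1(W')=(\pi\times\Z)/\nc{(\mu_\gamma,1)}\cong\pi/\nc{[\mu_\gamma,\pi]}.$$
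The quotient map is induced by the affine embedding $W\cong W'\cap\{\tau=1\}$, which takes the other arcs to arcs in $W'$. Repeating the construction gives a hypersurface complement with group $\pi/[\pi,N]$. Add the hyperplane at infinity and apply the Zariski--Lefschetz theorem to a general plane.
\end{proof}

\subsection{Orbifold groups}
\begin{lemma}
Let $X$ be a smooth projective variety of dimension at least $2$, let $D=\bigcup D_j$ be a simple normal crossing divisor with meridians $\mu_j$, and let $m_j\geq1$. There is a smooth projective surface $Y$ and a morphism $q:Y\to X$ such that
$$\pi_1(Y)\cong\pi_1(X-D)/\nc{\mu_j^{m_j}}.$$
For every line bundle $L$ on $X$ we also have $\pi_1\big((q^*L)^\times\big)\cong\pi_1\big(L^\times|_{X-D}\big)/\nc{\mu_j^{m_j}}$, compatibly with the classes of the fibers.
\end{lemma}

\begin{proof}
Let $s_j$ be a section of $\mathcal{O}(D_j)$ with divisor $D_j$. Take the monomials of degree $m_j$ in $u_1,u_2,v_1,v_2$, and multiply by $s_j$ those which involve some $v_i$. They define a map from $(X-D_j)\times\CP^3$ to a projective bundle over $X$. Let $\mathcal{W}_j$ be the normalization of the closure of the image. Locally on $X$, write $s_j=\zeta^{m_j}$ and $v'=\zeta v$. In terms of $(\zeta,[u:v'])$ our monomials have no common zero, and they are invariant under
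$$(\zeta,[u:v'])\mapsto(\xi\zeta,[u:\xi v']),\qquad\xi^{m_j}=1.$$
So $\mathcal{W}_j$ is locally the quotient by this action, which is free outside a set of codimension $3$.

The fiber product $\mathcal{W}$ of the $\mathcal{W}_j$ over $X$ is projective. It is locally the quotient of a manifold by a finite group acting freely outside a set of codimension at least $3$. Its smooth locus $\mathcal{W}^\circ$ is the union of $(X-D)\times\prod\CP^3$ and one irreducible divisor over each $D_j$, whose meridian is $\mu_j^{m_j}$. This gives both formulas with $\mathcal{W}^\circ$ in place of $Y$. A general two-dimensional linear section $Y$ of $\mathcal{W}$ is smooth and lies in $\mathcal{W}^\circ$. The inclusion $Y\subset\mathcal{W}^\circ$ is bijective on $\pi_1$ and surjective on $\pi_2$ (\cite{GM}, II.1.2), and the lemma follows.
\end{proof}

\section{Lines in the ball and the parity of a line bundle}

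For a smooth projective surface $Y$ and a line bundle $L$, let $Q(Y,L)$ be the quotient of $\pi_1(L^\times)$ by the square of the class of the fiber. Let $z$ be the image of that class. It is central, and $Q(Y,L)/\langle z\rangle=\pi_1(Y)$. By the homotopy sequence of $L^\times$, we have $z=1$ if and only if $L$ has odd degree on some map $S^2\to Y$. In this case the pair is \emph{odd}; otherwise it is \emph{even}.

\begin{prop}
There is an algorithm which assigns to $w$ a pair $(Y_w,L_w)$ over $\Qb$, such that $\pi_1(Y_w)$ is infinite and the pair is odd if and only if $w=1$ in $G$.
\end{prop}

\subsection{A central involution}
Groups with unsolvable word problem exist by the Novikov--Boone theorem. After amalgamating such a group with a dihedral group along each generator, we may assume that
$$G=\langle a_1,\dots,a_k\mid a_i^2,\ r_1,\dots,r_l\rangle.$$
Let $H_w$ have generators $a_1,\dots,a_k,x,t,z$, all of square $1$, with $z$ central and with the further relations
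$$r_ja_ir_j^{-1}=a_i,\qquad r_jxr_j^{-1}=x,\qquad txt=x,\qquad tyt=zy,$$
where $y=wxw^{-1}$.

Then \emph{$z=1$ in $H_w$ if and only if $w=1$ in $G$}. Indeed, if $w=1$ in $G$, then $w$ commutes with $x$ in $H_w$, so $y=x$ and $z=1$. If $w\neq1$, then the subgroup $J=\langle x,y,z\rangle$ of $(G*\langle x\rangle)\times\langle z\rangle$ is the product of an infinite dihedral group and $\langle z\rangle$. It has an involutive automorphism $t$ which fixes $x,z$ and sends $y$ to $zy$. The group $H_w$ maps to the amalgam of $(G*\langle x\rangle)\times\langle z\rangle$ and $J\rtimes\langle t\rangle$ over $J$, in which $z\neq1$.

Each of the further relations says that a conjugate of a generator equals that generator, possibly times $z$. Introduce a new generator for each intermediate conjugate. Then $H_w$ is presented by generators $x_1,\dots,x_m$ and a central generator $z$, all of square $1$, with relations of the forms
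\begin{equation}\label{wirt}
x_k=z^\epsilon x_i\quad(i\neq k),\qquad\qquad x_k=x_jx_ix_j\quad(i,j,k\text{ distinct}).
\end{equation}

\subsection{Signed arrangements}
A \emph{signed arrangement} in a convex domain of $\C^2$ is a locally finite set $\cH$ of complex affine lines, no three through a point of the domain, with a sign $\epsilon(p)\in\{0,1\}$ at each node $p$. For a connected open subset $O$, define
$$\Pi(O)=\Pi(O,\cH)=\big(\pi_1(O-\cH)\times\langle z\mid z^2\rangle\big)\big/\nc{\mu^2,\ \mu_p\mu_p'z^{\epsilon(p)}}.$$
Here $\mu$ runs over all meridians, $p$ runs over the nodes in $O$, and $\mu_p,\mu'_p$ are the two commuting meridians at $p$.

These groups satisfy van Kampen's theorem. The total linking number modulo $2$ gives a character of $\Pi(O)$ which is $-1$ on meridians and $1$ on $z$. If $O$ is convex and meets no line, then $\Pi(O)=\langle z\rangle$. If $O$ is convex and meets exactly one line, or exactly two lines which cross in $O$, then $\Pi(O)=\langle z\rangle\times\langle\mu\rangle$ has order $4$.

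Let $K=\Q(\sqrt2,i)$ and $\B=\{|z_1|^2+|z_2|^2<\sqrt2\}\subset\C^2$.

\begin{lemma}
One can compute from $w$ a finite signed arrangement $\cK$ in $\B$, defined over $K$, such that $z=1$ in $\Pi(\B,\cK)$ if and only if $w=1$.
\end{lemma}

\begin{proof}
We show that there is an arrangement with homomorphisms $H_w\to\Pi(\B,\cK)\to H_w$ preserving $z$. It can then be found by (E1) and (E2). We first work in $\Omega=\{(\xi,\eta):\operatorname{Im}\eta>|\xi|^2\}$.

\noindent\textbf{Step 1.} \emph{The arrangement.} Choose distinct points $c_1,\dots,c_m\in\Z[i]$, and disjoint simple paths to them from a base point. Identify $x_1,\dots,x_m$ with the corresponding generators of $\pi_1(\C-\{c_i\})$. A simple path $\alpha$ from $c_i$ to $c_k$ which avoids the other points determines a pair of meridians $x_\alpha,x_\alpha'$, up to simultaneous conjugation. Modulo the squares, each relation (\ref{wirt}) has the form $x_\alpha'=z^\epsilon x_\alpha$. For the first type, $\alpha$ is the union of two of the chosen paths. For the second, it follows the boundary of a neighborhood of three of them, passing around $c_j$.

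For small $\delta=1/N$, we may take $\alpha$ to be an edge path $c_i=m_0,\dots,m_l=c_k$ in the grid $\delta\Z[i]$, in which non-consecutive vertices are not adjacent. Let $A_j$ be the open disc of radius $0.6\,\delta$ about $m_j$. Only consecutive discs meet, so their union $N_\alpha$ is simply connected, and it contains no $c_j$ other than $c_i$ and $c_k$. Let $\ell_j$ be the line
$$\eta=\lambda_j(\xi):=2i\bar m_j\xi+i(0.36\,\delta^2-|m_j|^2)+u_j,\qquad u_j\in\mathbb{R}.$$
Since $\operatorname{Im}\lambda_j(\xi)-|\xi|^2=0.36\,\delta^2-|\xi-m_j|^2$, the set $\ell_j\cap\Omega$ is a graph over $A_j$. Choose the $u_j$ so that $\ell_j$ and $\ell_{j+1}$ meet over the midpoint of $[m_j,m_{j+1}]$. We call these lines the \emph{chain} of $\alpha$. By adding a constant to the $u_j$, we place the chains of different relations in disjoint slabs $\Omega_\alpha=\Omega\cap\{\operatorname{Re}\eta\in I_\alpha\}$, where the $I_\alpha$ are open intervals.

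The arrangement consists of all the chains and the vertical lines $\{\xi=c_i\}$. For each relation, give the sign $\epsilon$ to the node $\ell_l\cap\{\xi=c_k\}$. All other nodes have sign $0$.

\noindent\textbf{Step 2.} \emph{The map $H_w\to\Pi(\Omega)$.} For real $u$, the section $\xi\mapsto(\xi,u+i(|\xi|^2+1))$ misses all chains. It induces a homomorphism $\pi_1(\C-\{c_i\})\to\Pi(\Omega)$ which takes meridians to meridians, and which does not depend on $u$ up to conjugacy. To check the relation of $\alpha$, take $u\in I_\alpha$. Cut $\alpha$ at its vertices and at the points at distance $\delta/4$ from them. The part of $\Omega_\alpha$ over a thin convex neighborhood of each piece is convex, and it meets either one line or two lines which cross in it. So all meridians in it agree, except for the factor $z^\epsilon$ in the last piece. The overlap of consecutive pieces contains a meridian of the chain and a point of the section. Hence $x_\alpha'=z^\epsilon x_\alpha$ in $\Pi(\Omega)$.

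\noindent\textbf{Step 3.} \emph{The map $\Pi(\Omega)\to H_w$.} Let $\mathcal{T}$ be the pull-back by $\xi$ of the $H_w$-torsor on $\C-\{c_i\}$ with monodromies $x_i$. Over $N_\alpha$, it reduces to the abelian group $\langle x_\alpha,z\rangle$. On $O_\alpha=\Omega_\alpha\cap\{\xi\in N_\alpha\}$, twist it by the double cover $\sqrt{\prod_j(\eta-\lambda_j(\xi))}$, letting the deck transformation act by $x_\alpha$. This square root is single-valued off the set where some $\eta-\lambda_j(\xi)$ lies in $i\mathbb{R}_{\le0}$. That set is closed in $\Omega$ and contained in $O_\alpha$. So the twisted torsors glue with $\mathcal{T}$ to a torsor on the complement of the arrangement. In $O_\alpha$, its monodromy is $x_\alpha$ around the chain and around $\{\xi=c_i\}$, and $z^\epsilon x_\alpha$ around $\{\xi=c_k\}$. Thus the defining relations of $\Pi(\Omega)$ hold.

\noindent\textbf{Step 4.} \emph{Passage to $\B$.} As $\kappa\to0$, the ellipsoids $\Omega_\kappa=\{\operatorname{Im}\eta>|\xi|^2+\kappa|\eta|^2\}$ exhaust $\Omega$. Since $H_w$ is finitely presented, the map of Step 2 factors through $\Pi(\Omega_\kappa)$ for small $\kappa$. For general $\kappa$, the lines are transverse to $\partial\Omega_\kappa$ and no two meet on it, so small perturbations do not change the topology. Identify $\Omega_\kappa$ with $\B$ by a complex affine map, and perturb the lines so that they are defined over $K$.
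\end{proof}

\subsection{From the ball to a ball quotient}
Regard $\B$ as the set of negative lines for the form $h(x,y)=x_1\bar y_1+x_2\bar y_2-\sqrt2\,x_3\bar y_3$, with the distance
$$\cosh^2d(x,y)=\frac{|h(x,y)|^2}{h(x,x)h(y,y)}.$$
We use the following facts (see \cite{Go}). The space $\B$ is CAT$(-1)$, complex lines are totally geodesic, and metric balls $B(x,r)$ are convex in $\C^2$. If $x_\ell$ is the point of a line $\ell$ nearest to $x$, then
\begin{equation}\label{pyth}
\cosh d(x,y)=\cosh d(x,x_\ell)\,\cosh d(x_\ell,y)\qquad\text{for }y\in\ell.
\end{equation}

The Galois conjugate of $h$ is positive definite, so $h$ is anisotropic over $K$. Therefore no two lines of $\cK$ meet on $\partial\B$. Let $o$ be the origin. For each $s$, there is then a number $\beta(s)$ such that every point at distance at most $s$ from two lines of $\cK$ lies in $B(o,\beta(s))$. Choose $\rho$ such that $B(o,\rho)$ meets all lines and contains all nodes of $\cK$, and set
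$$\rho_0=\beta(\rho),\quad\rho_1=\rho+\rho_0,\quad R_0=2\rho_0+\beta(\rho_1+2),\quad R_1=R_0+2\rho_1+3,\quad R=3R_1.$$
Let $\mathcal{O}=\Z[\sqrt2,i]$, and let $\Gamma$ be the congruence subgroup of level $N\geq3$ in $U(h,\mathcal{O})$. It is a torsion-free cocompact lattice. Put $\cH=\Gamma\cK$.

\begin{lemma}
For $N$ larger than a computable bound, $d(o,\gamma o)>2R$ for all $\gamma\neq1$ in $\Gamma$. Moreover, for every $x\in\B$, the lines of $\cH$ which meet $B(x,R)$ belong to $g\cK$ for some $g\in U(h,\C)$.
\end{lemma}

\begin{proof}
Only finitely many elements of $U(h,\mathcal{O})$ move $o$ by at most $2R$, which gives the first claim. Write the lines of $\cK$ as $a_i^\perp$ with $a_i\in\mathcal{O}^3$. Let $v_k=\gamma_ka_{i_k}$, with $\gamma_k\in\Gamma$, be normal vectors of the lines which meet $B(x,R)$. The numbers $h(v_k,v_l)-h(a_{i_k},a_{i_l})$ lie in $N\mathcal{O}$. They are bounded independently of $N$, because
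$$|h(v_k,v_l)|^2\le\cosh^2(2R)\,h(a_{i_k},a_{i_k})\,h(a_{i_l},a_{i_l}).$$
Their Galois conjugates are bounded as well, by the Cauchy--Schwarz inequality. So they vanish for large $N$. Since $h$ is anisotropic, the assignment $a_{i_k}\mapsto v_k$ defines an isometry between subspaces of $K^3$. It extends by Witt's theorem.
\end{proof}

Fix such an $N$. Then $\cH$ is locally finite, and no three of its lines meet. The lines which meet $B(\gamma o,R)$ are exactly those of $\gamma\cK$. Give the nodes of each $\gamma\cK$ the signs of $\cK$, and give all other nodes of $\cH$ the sign $0$.

\begin{lemma}
We have $z=1$ in $\Pi(\B,\cH)$ if and only if $z=1$ in $\Pi(\B,\cK)$.
\end{lemma}

\begin{proof}
Outside $B(o,\rho)$, the lines of $\cK$ are disjoint and transverse to the spheres about $o$. Hence $\Pi(\B,\cK)\cong\Pi(B(o,R_1),\cH)$, which proves one implication.

Assume now that $z\ne1$ in $\Pi(\B,\cK)$. From here on, $\Pi$ refers to $\cH$. Then $z\neq1$ in $\Pi(V)$ for every ball $V$ of radius at most $R_1$. Indeed, either $V$ contains no node of sign $1$, and $\Pi(V)$ retracts onto $\langle z\rangle$, or $V$ lies in some $B(\gamma o,R)$. We will exhaust $\B$ by adding such balls one at a time.

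Let $f=d(o,\cdot)$. Call the nodes and the points $o_\ell$, for $\ell\in\cH$, \emph{critical}.

\noindent\textbf{Step 1.} There are balls $V_j=B(c_j,r_j)$ with $r_j\le R_1$, and numbers $R_1=t_0<t_1<t_2<\cdots$ tending to infinity, such that for $j\geq1$:
\begin{itemize}
\item[(i)] the \emph{caps} $\overline V_j\cap\{f\geq t_j\}$ are pairwise disjoint;
\item[(ii)] $V_j\cap B(o,t_j)$ is non-empty and meets at most one line;
\item[(iii)] every critical point outside $B(o,R_1)$ lies in some $V_j\cap\{f>t_j\}$;
\item[(iv)] at each $x\in\partial V_j$ with $f(x)\geq t_j$, both $f$ and $d(c_j,\cdot)$ have negative derivative along some vector, which is tangent to the line of $\cH$ through $x$ if there is one.
\end{itemize}

Let $\Xi$ be the set of points at distance less than $\rho$ from two lines of $\cH$. For $c\in\Xi$ and $g$ as in Lemma 3.3, we have $d(c,go)<\rho_0$. Therefore:
\begin{itemize}
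\item[(a)] every line which meets $B(c,R)$ meets $B(c,\rho_1)$;
\item[(b)] every point at distance at most $s$ from two such lines lies in $B(c,\rho_0+\beta(s))$.
\end{itemize}
In particular, $\Xi\cap B(c,R-\rho)\subset B(c,2\rho_0)$. Choose a maximal $2\rho_0$-separated subset of $\Xi$ containing $o$. Its points are more than $2R_1$ apart, and every node is within $2\rho_0$ of one of them. For each such point $c\neq o$, take $V=B(c,R_1)$ and a number $t$ with
$$f(c)-R_0-1<t<f(c)-R_0.$$
Choose these numbers distinct, and different from all $f(o_\ell)$. Then (i) holds, and (iii) holds for nodes.

To prove (ii), let $y\in\ell\cap V\cap B(o,t)$. The Gromov product $(o|y)_c$ is at least $f(c)-f(y)>R_0$. So the point of $[c,o]$ at distance $R_0$ from $c$ lies within $2$ of $[c,y]$. By (a) and convexity, it lies within $\rho_1+2$ of $\ell$. By (b), this can happen for only one line $\ell$.

Off the lines, (iv) can fail only for $x\in[o,c]$, and then $f(x)=f(c)-R_1<t$. On a line $\ell$, by (\ref{pyth}), it can fail only for $x\in[o_\ell,c_\ell]$. In that case (\ref{pyth}) gives $\cosh f(c_\ell)\geq\cosh f(x)\cosh d(x,c_\ell)$. Since $d(c,c_\ell)\le\rho_1$, we obtain
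$$f(x)\le f(c_\ell)-d(x,c_\ell)+\log4\le f(c)+2\rho_1-R_1+\log4<t.$$
This proves (iv). It also shows that a point $o_\ell$ which lies in the cap lies in $V\cap\{f>t\}$.

Each remaining point $o_\ell$ outside $B(o,R_1)$ has $f(o_\ell)\geq R$ and lies in none of these caps. Around it, take a ball $V$ of small radius $r$ which meets no other line, and a new number $t\in(f(o_\ell)-r,f(o_\ell))$. For small enough radii, (i)--(iv) continue to hold. Finally, order all the balls by their numbers $t$.

\noindent\textbf{Step 2.} Set
$$O_j=B(o,t_j)\cup V_1\cup\dots\cup V_j,\qquad O_j'=B(o,t_{j+1})\cup V_1\cup\dots\cup V_j.$$
We claim that $\Pi(O_j)\to\Pi(O_j')$ is an isomorphism. By (i) and (iii), the compact set $\overline{O_j'}-O_j$ contains no critical point, and each of its points lies on at most one $\partial V_i$ with $i\le j$. By (iv) and a partition of unity, there is a compactly supported vector field on $\B$ which is tangent to all lines and has the following property. On $\overline{O_j'}-O_j$ it strictly decreases $f$, and at the points of this set on $\partial V_i$, $i\le j$, it also strictly decreases $d(c_i,\cdot)$. Its forward flow preserves $O_j$ and $O_j'$, and carries $O_j'$ into $O_j$ in bounded time. So $O_j-\cH\subset O_j'-\cH$ is a homotopy equivalence. The two sets have the same nodes, and the flow takes meridians to meridians. This proves the claim.

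\noindent\textbf{Step 3.} We have $O_{j+1}=O_j'\cup V_{j+1}$. By (i), the intersection of these two sets is the convex set $V_{j+1}\cap B(o,t_{j+1})$. By (ii), its group is $\langle z\rangle$ or $\langle z\rangle\times\langle\mu\rangle$. Suppose that $z\neq1$ in $\Pi(O_j')$. The linking number character shows that the group of the intersection injects into both $\Pi(O_j')$ and $\Pi(V_{j+1})$. So $\Pi(O_{j+1})$ is an amalgamated free product, and $z\neq1$ in it. By induction, $z\neq1$ in every $\Pi(O_j)$, and hence in their limit $\Pi(\B)$.
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
The quotient $X=\B/\Gamma$ is a smooth projective surface, and the image $D$ of $\cH$ is a nodal curve with signed nodes. Define $\Pi(X)$ by the same formula as before. There is an exact sequence
$$1\to\Pi(\B,\cH)\to\Pi(X)\to\Gamma\to1.$$
So $z=1$ in $\Pi(X)$ if and only if $w=1$.

Blow up all nodes $p$ of $D$. Let $F_p$ be the exceptional curves, and let $L=\mathcal{O}(\sum\epsilon(p)F_p)$. The bundle $L^\times$ is trivial over $X-D$, and the meridian of its restriction to $F_p$ is $\mu_p\mu_p'z^{\pm\epsilon(p)}$. Apply Lemma 2.2 to the strict transform of $D$, with all $m_j=2$. We obtain a pair $(Y,q^*L)$ and an isomorphism $Q(Y,q^*L)\cong\Pi(X)$ preserving $z$. In particular, $\pi_1(Y)$ maps onto $\Gamma$.

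It remains to find such a pair effectively. The constants above, and $N$, can be computed by (E1). For increasing $r$, list the finitely many $\gamma\in\Gamma$ with $d(o,\gamma o)\le r$, until their bisectors cut out a region contained in $B(o,r/2)$. This region is the Dirichlet domain. With its face pairings, it describes $(X,D)$ semi-algebraically. So we can compute a presentation of $\Pi(X)$, and then find $(Y_w,L_w)$ by (E2).
\end{proof}

\section{Surface braids and discriminant complements}

The goal of this section is the following result.

\begin{thm}
Let $Y$ be a smooth projective surface and $L$ a line bundle on $Y$. One can construct a hypersurface complement $W\subset\C^m$, finitely many arcs $\gamma_j$ in $W$, and an integer $\nu\geq1$, such that the group $\Lambda=\pi_1(W)/\nc{\mu_{\gamma_j}}$ is perfect and has the following properties.
\begin{itemize}
\item[(a)] If $(Y,L)$ is odd, then $\Lambda$ is trivial.
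\item[(b)] If $(Y,L)$ is even, then $\Lambda$ has a non-trivial quotient in which $\mu^\nu=1$ for every boundary meridian $\mu$ of every smooth compactification of $W$. This quotient is infinite if $\pi_1(Y)$ is infinite.
\end{itemize}
Over $\Qb$ the construction is effective.
\end{thm}

\subsection{The family}
Choose a very ample bundle $A$ and a Lefschetz pencil $(\Sigma_t)_{t\in\CP^1}$ in $|A|$, whose members are irreducible of arithmetic genus $g\geq2$, with $\Sigma_\infty$ smooth. Let $t_1,\dots,t_r$ be the parameters of the nodal members. Tensoring $L$ with an even power of $A$ does not change its parity. So we may assume that $n:=L\cdot A\geq2g+5$, and that $\mathcal{V}=H^0(Y,L)$ maps onto $H^0(\Sigma_t,L)$ for all $t$. Set
$$W=\{(t,s)\in\C\times\mathcal{V}:\ \Sigma_t\text{ is smooth and }s|_{\Sigma_t}\text{ has }n\text{ simple zeros}\}.$$
Its complement is the union of the hyperplanes $\{t=t_i\}$ and an irreducible discriminant hypersurface. The projection $W\to\C$, with fibers $W_t$, is a fiber bundle outside a finite set. Take a base point $(t_0,s)$ with $t_0$ outside this set. Write $\Sigma=\Sigma_{t_0}$, and let $Z\subset\Sigma$ be the zero set of $s$.

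Since $g\geq2$, the braid group $B_n(\Sigma)$ is a subgroup of the mapping class group $\operatorname{Mod}(\Sigma,Z)$. We write $T_c$ for the Dehn twist about a curve $c$, and $P_p(\omega)$ for the map which pushes a point $p$ along a loop $\omega$ (see \cite{FM}). Let
$$E=\ker\big(B_n(\Sigma)\to H_1(\Sigma;\Z)\big),$$
where a braid is sent to the sum of its strands. We need the following theorem, stated by Dolgachev and Libgober \cite{DL} and proved by Shimada.

\begin{thm}[\cite{Sh1}, \cite{Sh2}]
Let $\mathcal{L}$ be a line bundle of degree $n\geq2g+5$ on $\Sigma$, and let $\Delta\subset|\mathcal{L}|$ be the set of non-reduced divisors. Then the natural map $\pi_1(|\mathcal{L}|-\Delta)\to B_n(\Sigma)$ is injective, with image $E$.
\end{thm}

\emph{Note.} In \cite{Sh1} the bundle is general. In \cite{Sh2} this is replaced by the condition that a general plane section of $\Delta$ has only nodes and cusps. The condition holds for $n\geq2g+5$, since divisors of degree at most $6$ then impose independent conditions on $|\mathcal{L}|$.

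Multiplying $s$ by the unit circle defines a central element $\zeta\in\pi_1(W)$. Put $\pi=\pi_1(W)/\langle\zeta\rangle$, and let $\theta:\pi\to\operatorname{Mod}(\Sigma,Z)$ be the geometric monodromy. By Theorem 4.2, $\pi_1(W_{t_0})/\langle\zeta\rangle=E$. Hence \emph{$E$ is a normal subgroup of $\pi$, on which $\theta$ is the inclusion}. In particular, $\pi$ acts on $E$ through conjugation by its image under $\theta$. Since $\Delta$ is irreducible, $E$ is normally generated by a half twist.

Any braid can be corrected into $E$ by pushing one point along a loop which avoids given discs. Thus:
\begin{itemize}
\item[$(*)$] $E$ acts transitively on the configurations of disjoint discs in $\Sigma$ which contain prescribed numbers of points of $Z$, at most five in all.
\end{itemize}

\subsection{The arcs}
We use arcs of three kinds, with parameter $\tau$.

\noindent(1) \ The arc $(t_0,\tau s)$. Its loop is $\zeta$.

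\noindent(2) \ Let $s_0|_\Sigma$ have one zero of order $k$ and simple zeros elsewhere, and let $s_1$ be non-zero at the multiple zero. The loop of $(t_0,s_0+\tau^ls_1)$ is the braid $(\sigma_1\cdots\sigma_{k-1})^l$ in a disc containing $k$ points. We take
$$(k,l)=(2,3),\ (3,6),\ (4,12),\ (5,10).$$
The loops are $\sigma_1^3$, $T_c^2$, $T_c^3$ and $T_c^2$ respectively, where $c$ is the boundary of the disc.

\noindent(3) \ Near the node of $\Sigma_{t_i}$, choose coordinates with $t-t_i=xy$. Let $s_0$ vanish at the node, be transverse to both branches there, and have simple zeros elsewhere on $\Sigma_{t_i}$. Let $s_1$ be non-zero at the node. Then $s_0/s_1=ax+by+\cdots$ with $ab\neq0$. For $0<|t-t_i|\ll|u|^2\ll1$, the section $s_0+us_1$ has two zeros in the neck of $\Sigma_t$, namely $p_+$ with $x\approx-u/a$ and $p_-$ with $y\approx-u/b$. The vanishing cycle $v_i=\{|x|=|y|\}$ runs between them.

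In this region, let $\lambda_i$ be the loop in the variable $t$ and $e_i$ the loop in the variable $u$. They commute, and $\lambda_i$ is a meridian of $\{t=t_i\}$. Connect them to the base point over a distinguished system of paths in the $t$-plane. Then $e_i\in E$, and
$$\theta(\lambda_i)=T_{v_i},\qquad e_i=P_{p_+}(\omega_+)P_{p_-}(\omega_-)=T_{v_+}T_{v_-}T_{v_i}^{-2}.$$
Here $\omega_\pm$ are opposite loops around the neck, and $v_\pm$ is the curve parallel to $v_i$ on the far side of $p_\pm$.

We take the two arcs $(t_i+\tau^3,s')$ and $(t_i+\tau^7,s_0+\tau^2s_1)$, where $s'$ is any section with $n$ simple zeros on the smooth part of $\Sigma_{t_i}$. Their loops are $\lambda_i^3$ and $\lambda_i^7e_i^2$, and
\begin{equation}\label{neck}
\theta(\lambda_i^3)=T_{v_i}^3,\qquad\theta(\lambda_i^7e_i^2)=T_{v_+}^2T_{v_i}^3T_{v_-}^2 .
\end{equation}

These are all the arcs, and we set $\nu=6\cdot n!$. Every choice made so far is subject only to decidable conditions, so the construction is effective over $\Qb$.

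A bar will denote the image in $\Lambda$. By $(*)$, the relations from (2) hold for every disc with the given number of points. From (3) we get
\begin{equation}\label{lam}
\bar\lambda_i=\bar e_i^{\,-2}.
\end{equation}
The group $\pi$ is normally generated by a half twist $\sigma$ and the $\lambda_i$. So $\Lambda$ is a quotient of $E$, normally generated by $\bar\sigma$. In its abelianization $\sigma^3=\sigma^{40}=1$, by the cases $k=2$ and $k=5$. Hence $\Lambda$ is perfect.

We also record how the group $Q=Q(Y,L)$ is seen on $\Sigma$.

\begin{lemma}
The map $s:\Sigma-Z\to L^\times$ identifies $Q$ with the quotient of $\pi_1(\Sigma-Z)$ in which all loops around points of $Z$ equal one central element $z$ of square $1$, and all $v_i$ are trivial. This remains true if each $v_i$ is replaced by its image under an element of $E$.
\end{lemma}

\begin{proof}
The group $\pi_1(L^\times|_\Sigma)$ is obtained from $\pi_1(\Sigma-Z)\times\Z$ by setting each loop around a zero equal to the class of the fiber. By Lefschetz theory, $\pi_1(L^\times)$ is obtained from $\pi_1(L^\times|_\Sigma)$ by killing those lifts of the vanishing cycles which extend over the thimbles. The section $s_0+us_1$ does not vanish on the small thimble at the node, so $s(v_i)$ is such a lift. An element of $E$ comes from a loop in $W_{t_0}$, and so it preserves the free homotopy class of $s(v_i)$ in $L^\times|_\Sigma$.
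\end{proof}

\subsection{The even case}
We prove Theorem 4.1(b). Assume that $z\neq1$. For $(t,s)\in W$, pull back the regular $Q$-cover of $L^\times$ by $s$, and complete it over the zeros of $s$. This gives a branched cover $\widehat\Sigma\to\Sigma_t$ with local monodromy $z$. These surfaces form a fiber bundle over $W$. So $\pi_1(W)$ acts on the module
$$M=\{m\in H_1(\widehat\Sigma;\mathbb{F}_3):zm=-m\}.$$

Let $c\subset\Sigma-Z$ be a simple closed curve whose class in $Q$ is $1$ or $z$. In the first case, $T_c$ lifts to the product of the twists about the components $\hat c$ of its preimage. So the lift of $T_c^3$ acts trivially on $M$. In the second case, $T_c^2$ lifts to this product. Each $\hat c$ is then invariant under $z$, so it has intersection number zero with $M$, and the lift of $T_c^2$ acts trivially. Similarly, a half twist lifts to the product of the twists about the components of the preimage of its defining segment, so its cube acts trivially. All these lifts are the identity over the complement of the support.

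The loop $\zeta$ acts as $-1$. Along an arc of kind (2) or (3), the curve and the section converge away from one point. So the monodromy of $\widehat\Sigma$ is the identity away from a neighborhood of that point, and it is the product of the lifts just described. The boundary of a disc with $k$ points has class $z^k$. The curve $v_i$ has class $1$, and $v_\pm$ have class $z$. By (2) and (\ref{neck}), all these loops act trivially. We obtain a homomorphism
$$\Lambda\to GL(M)/\{\pm1\}.$$

Let $a,b$ be adjacent segments joining three points of $Z$ in a disc. The preimage of this disc is a disjoint union of one-holed tori, indexed by $\pi_1(Y)$. In each of them, $a$ and $b$ lift to curves $\hat a,\hat b$ which meet once and whose classes lie in $M$. In particular, the classes of all these curves are linearly independent. The half twist about $a$ sends $\hat b$ to $\hat b\pm\hat a$, so the homomorphism is non-trivial. Next, drag $a$ along a loop $\phi$, and correct this braid into $E$ by pushing another point. The resulting element sends $\hat a$, up to sign, to its translate by the class of $\phi$ in $\pi_1(Y)$. So the image of $\Lambda$ is infinite if $\pi_1(Y)$ is.

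Finally, a boundary meridian $\mu$ is a small circle on a germ $\tau\mapsto(t(\tau),s(\tau))$ which is meromorphic at $0$. The curves $\Sigma_{t(\tau)}$ extend to a stable family with irreducible central fiber. After multiplying $s(\tau)$ by a power of $\tau$, which changes the action only by a sign, we may assume that it defines a holomorphic section which is not identically zero on that fiber. After a base change of degree $n!$, its zeros are $n$ sections. By blowing up, we obtain a family of nodal curves in which they are disjoint sections of the smooth locus. So $\mu^{n!}$ is a product of powers of twists about disjoint curves, and its lift is the identity over an open set of the original component. Each of these curves shrinks to a point of $Y$, so its class is $1$ or $z$. Hence $\mu^{6\cdot n!}$ acts as $\pm1$. This proves (b). \qed

\subsection{The odd case}
We prove Theorem 4.1(a). The idea is to make $Q$ act on a subset of $\Lambda$ in such a way that $z$ acts by inversion.

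Fix disjoint discs $D_1,D_2\subset\Sigma$, each containing two points of $Z$, and let $Z'$ be the set of the other points. By a \emph{bridge} we mean a simple path $\alpha$ from $\partial D_1$ to $\partial D_2$, whose interior avoids $D_1\cup D_2\cup Z'$. Let $c_\alpha$ be the boundary of a neighborhood of $D_1\cup\alpha\cup D_2$, and set
$$b_\alpha=\overline{T}_{c_\alpha}\,\overline{T}_{\partial D_1}^{\,-1}\,\overline{T}_{\partial D_2}^{\,-1}\in\Lambda.$$
The three factors commute and have cube $1$, so $b_\alpha^3=1$. If $h\in E$ preserves $D_1$ and $D_2$, then $b_{h\alpha}=\bar hb_\alpha\bar h^{-1}$.

\begin{lemma}
Let $p\in Z'$, and let $\omega$ be a loop at $p$ which avoids $D_1$, $D_2$ and the other points of $Z'$. Then $b_{P_p(\omega)\alpha}$ equals $b_\alpha$ if $\omega$ crosses $\alpha$ an even number of times, and $b_\alpha^{-1}$ otherwise. In particular, $b_{P_p(\omega^2)\alpha}=b_\alpha$ for all $\alpha$.
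\end{lemma}

\begin{proof}
Choose a disc which contains $D_1\cup\alpha\cup D_2$ and $p$, and no other point of $Z$. Let $u\in\Lambda$ be the twist about its boundary. The lantern relation in this disc reads
$$\overline{T}_{c_\alpha}\,xy=\overline{T}_{\partial D_1}\overline{T}_{\partial D_2}\,u,$$
where $x$ and $y$ are twists about curves enclosing $D_1\cup\{p\}$ and $D_2\cup\{p\}$. These curves enclose three points, and the disc contains five. So $x^2=y^2=u^2=1$, and $u$ commutes with $x$ and $y$. Therefore $b_\alpha=uyx$, and
$$x^{\pm1}b_\alpha x^{\mp1}=uxy=b_\alpha^{-1}.$$
Up to $T_{\partial D_1}$, the twist $x$ pushes $p$ along a loop $\omega_0$ around $D_1$ which crosses $\alpha$ once. The same computation applies to the image of this configuration under any mapping class $h$ preserving $D_1$ and $D_2$. Thus $b_{hP_p(\omega_0^{\pm1})\alpha}=b_{h\alpha}^{-1}$.

The group of loops $\omega$ is generated by $\omega_0$ and the loops which miss $\alpha$. Pushing along the latter fixes $\alpha$. The lemma follows by induction on the length of $\omega$ in these generators.
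\end{proof}

Let $\mathcal{B}=\{b_\alpha\}\subset\Lambda$. By the lemma, $\mathcal{B}$ is closed under inversion, which we denote by $\iota$. Collapse $D_1,D_2$ to points $q_1,q_2$, and let
$$\Phi=\pi_1(\Sigma-Z'-\{q_2\},\,q_1).$$
For $\phi\in\Phi$, let $P(\phi)$ be the braid which drags $D_1$ along $\phi$. It is well defined up to twisting $D_1$, which does not affect $c_\alpha$. Its class in $H_1(\Sigma)$ is $2[\phi]$, because $D_1$ contains two points. So $h=P_p(\omega^2)P(\phi)$ lies in $E$ if $[\omega]=-[\phi]$. By Lemma 4.4,
$$b_{P(\phi)\alpha}=b_{h\alpha}=\bar hb_\alpha\bar h^{-1}.$$
Hence the rule $\phi\cdot b_\alpha=b_{P(\phi)\alpha}$ is a well-defined action of $\Phi$ on $\mathcal{B}$, and it commutes with $\iota$.

\begin{lemma}
This action induces an action of $Q$ on $\mathcal{B}$ in which $z$ acts by $\iota$.
\end{lemma}

\begin{proof}
We check the relations of Lemma 4.3.

\noindent\textbf{Step 1.} \emph{A simple loop around a point $p\in Z'$ acts by $\iota$.} Dragging $D_1$ around $p$ is the same as pushing $p$ around $D_1$. The latter loop separates $D_1$ from $D_2$, so it crosses every bridge an odd number of times. Apply Lemma 4.4.

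\noindent\textbf{Step 2.} \emph{A simple loop around $q_2$ acts trivially.} It acts as $T_c^{\pm1}$, where $c=c_{\alpha'}$ for some bridge $\alpha'$. Let $c'$ bound a larger disc containing one more point $p$. Then $T_{c'}T_c^{-1}=P_p(\omega)$, where $\omega$ is a loop around $c$. Since $\overline T_{c'}^{\,2}=\overline T_c^{\,3}=1$, we get
$$\overline T_c=\overline T_c^{\,-2}=\overline{P_p(\omega^2)}.$$
By Lemma 4.4, this element commutes with every $b_\alpha$.

\noindent\textbf{Step 3.} \emph{The vanishing cycles act trivially.} The curve $v_i$ is non-separating. By $(*)$, after conjugating $\lambda_i$ and $e_i$ by an element of $E$, we may assume that the neck containing $v_i$ and $p_\pm$ is disjoint from $D_1\cup D_2$. Recall that $\lambda_i$ acts on $E$ as $T_{v_i}$, and that $e_i^2=P_{p_+}(\omega_+^2)P_{p_-}(\omega_-^2)$. By (\ref{lam}) and Lemma 4.4,
$$b_{T_{v_i}\alpha}=\bar\lambda_ib_\alpha\bar\lambda_i^{-1}=\bar e_i^{\,-2}b_\alpha\bar e_i^{\,2}=b_\alpha\qquad\text{for all }\alpha.$$
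Since $P(T_{v_i}\phi)=T_{v_i}P(\phi)T_{v_i}^{-1}$, the loops $\phi$ and $T_{v_i}\phi$ act in the same way on $\mathcal{B}$. Choose $\phi$ crossing $v_i$ once. Then $\phi^{-1}\cdot T_{v_i}\phi$ is conjugate to $v_i^{\pm1}$, so $v_i$ acts trivially.

We now have an action of $\pi_1(\Sigma-Z'-D_1-D_2)$ in which $\partial D_1$ and $\partial D_2$ act trivially. Extend it to $\pi_1(\Sigma-Z)$ by letting the loops around the four remaining points act by $\iota$. By Lemma 4.3, it factors through $Q$.
\end{proof}

Assume now that $z=1$. Then $b_\alpha=b_\alpha^{-1}$, and since $b_\alpha^3=1$ we get $b_\alpha=1$. Let $\sigma_1,\dots,\sigma_4\in\Lambda$ be the standard half twists in a disc with five points, where $\sigma_1,\sigma_2,\sigma_3$ correspond to $D_1,\alpha,D_2$. Then
$$\overline T_{c_\alpha}=\sigma_1^2\sigma_3^2=(\sigma_1\sigma_3)^{-1},$$
and this element commutes with $\sigma_2$. So $\sigma_3\sigma_2\sigma_3^{-1}=\sigma_1^{-1}\sigma_2\sigma_1$. By the braid relation, the left side equals $\sigma_2^{-1}\sigma_3\sigma_2$. Hence $\sigma_3\in\langle\sigma_1,\sigma_2\rangle$, and $\sigma_3$ commutes with $\sigma_4$.

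Two elements which commute and satisfy the braid relation are equal. Thus $\sigma_3=\sigma_4$, then $\sigma_2=\sigma_3$, and then $\sigma_1=\sigma_2$. The relations for $k=2$ and $k=5$ now give $\sigma_1^3=\sigma_1^{40}=1$, so $\sigma_1=1$. Since $\Lambda$ is normally generated by $\sigma_1$, it is trivial. This completes the proof of Theorem 4.1. \qed

\section{The Main Theorems}

Apply Theorem 4.1 to the pair $(Y_w,L_w)$ of Proposition 3.1. We obtain, effectively, a hypersurface complement $W$, arcs $\gamma_j$ and an integer $\nu$. The resulting perfect group $\Lambda_w$ is trivial if $w=1$ and infinite if $w\neq1$.

\begin{thm}
There is an algorithm which assigns to $w$ a reduced plane curve $C_w$ over $\Qb$, such that $\pi_1(\CP^2-C_w)$ is a central extension of $\Lambda_w$. This group is abelian if $w=1$, and has an infinite perfect quotient if $w\neq1$. Hence no algorithm decides whether the complement of a plane curve has abelian fundamental group.
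\end{thm}

\begin{proof}
Let $N\subset\pi_1(W)$ be the normal closure of the loops $\mu_{\gamma_j}$. The group $\pi_1(W)/[\pi_1(W),N]$ is a central extension of $\Lambda_w$, and we can compute a presentation of it by (E1). By Lemma 2.1, it is the group of a plane curve. By (E2), we can find such a curve over $\Qb$. An algorithm for commutativity would therefore solve the word problem in $G$.
\end{proof}

\begin{thm}
There is an algorithm which assigns to $w$ a smooth projective surface $S_w$ over $\Qb$, such that $\pi_1(S_w)$ is trivial if $w=1$, and infinite if $w\neq1$. Hence no algorithm decides whether a smooth projective surface is simply connected, or whether its fundamental group is finite.
\end{thm}

\begin{proof}
By effective resolution of singularities, compute a smooth projective compactification of $W$ whose boundary $D=\bigcup D_k$ has simple normal crossings. Blow up points until every arc $\gamma_j$ meets $D$, at $\tau=0$, in a smooth point of $D$. If $\gamma_j$ meets $D_k$ there with multiplicity $l_j$, then $\mu_{\gamma_j}=\mu_k^{l_j}$. Let $m_k$ be the greatest common divisor of $\nu$ and the numbers $l_j$ of the arcs which land on $D_k$. Set
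$$\Lambda_w^*=\pi_1(W)/\nc{\mu_k^{m_k}}.$$
This group is a quotient of $\Lambda_w$, so it is trivial if $w=1$. If $w\neq1$, it maps onto the infinite quotient of Theorem 4.1(b). By Lemma 2.2, $\Lambda_w^*$ is the fundamental group of a smooth projective surface. We find $S_w$ by (E1) and (E2).
\end{proof}

\emph{Note.} Having a non-trivial finite quotient is a semi-decidable property, while $w\neq1$ is not. So for some $w$ the group $\pi_1(S_w)$ is infinite and has no non-trivial finite quotient. Such groups were found in \cite{HW}; our proof does not use them.

\begin{cor}
No algorithm decides whether two smooth projective surfaces over $\Qb$ are homeomorphic.
\end{cor}

\begin{proof}
Suppose there were one, and let $S$ be a smooth projective surface. Compute $\chi=\chi(\mathcal{O}_S)$. If $\chi\le0$, then $S$ is not simply connected. Otherwise, blow up at least one point of $S$ to obtain a surface $S'$ with $K_{S'}^2<0$. Let $S''$ be the blow-up at $-K_{S'}^2$ points of a simply connected minimal elliptic surface with $\chi(\mathcal{O})=\chi$. (For $\chi=1$, take the rational elliptic surface.)

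If $S$ is simply connected, then $S'$ and $S''$ have odd indefinite intersection forms of the same rank and signature. So they are homeomorphic, by Freedman's theorem \cite{Fr}. Conversely, if they are homeomorphic, then $S$ is simply connected. This contradicts Theorem 5.2.
\end{proof}

\section{On the Alexander modules and the Milnor fiber}

In this section we return to the invariants of \cite{Li1} and \cite{Ma}. They do not separate the two cases of Theorem 5.1. Let $s$ be the number of components of $C_w$, and define $\cU$ and $\cU^c$ for $C_w$ as in the introduction.

\begin{prop}
For every $w$, the commutator subgroup of $\pi_1(\cU)$ is perfect, and $H_1(\cU^c;\Z)\cong\Z^{s-1}$ with trivial action of $t$. In particular, $\delta_1(t)=(t-1)^{s-1}$. The commutator subgroup is trivial if and only if $w=1$.
\end{prop}

\begin{proof}
The group $\pi_1(\CP^2-C_w)$ is a central extension of a perfect group. So it is generated by its center and its commutator subgroup, and the latter is perfect. The group $\pi_1(\cU)$ is a central extension of it by the meridian of the generic line, which has infinite order in $H_1(\cU)=\Z^s$. So the two groups have isomorphic commutator subgroups.

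The subgroup $\pi_1(\cU^c)$ contains this perfect commutator subgroup. Hence $H_1(\cU^c)$ is the kernel of the linking number $\Z^s\to\Z$. The last claim follows from Theorem 5.1.
\end{proof}

Thus no solvable quotient of $\pi_1(\cU)$ distinguishes $C_w$ from a nodal curve with the same number of components. The same undecidability holds for singularities.

\begin{cor}
For each $n\geq2$, no algorithm decides whether the Milnor fiber of a square-free homogeneous polynomial in $\Qb[x_0,\dots,x_n]$ has abelian fundamental group.
\end{cor}

\begin{proof}
Let $f$ be an equation of $C_w$, regarded as a polynomial in $n+1$ variables. Its Milnor fiber is the product of $\C^{n-2}$ and a connected cyclic cover of $\CP^2-C_w$. So its fundamental group contains the commutator subgroup of $\pi_1(\CP^2-C_w)$, and it maps onto the perfect group $\Lambda_w$. It is therefore abelian if and only if $w=1$.
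\end{proof}

\section{Examples}

\noindent\textbf{Example 7.1: }\emph{The projective plane}\newline
Let $Y=\CP^2$ and $L=\mathcal{O}(k)$ with $k$ large. The pair is odd exactly when $k$ is odd, and then $\Lambda$ is trivial. For even $k$ we have $Q=\Z/2$, and $\widehat\Sigma$ is the double cover of $\Sigma$ branched along $Z$. The module $M$ is the first homology of its Prym variety with coefficients in $\mathbb{F}_3$.\newline

\noindent\textbf{Example 7.2: }\emph{Aspherical surfaces}\newline
If $Y$ is an abelian surface or a ball quotient, then $\pi_2(Y)=0$ and every pair $(Y,L)$ is even. So $\Lambda$ is infinite, and $M$ is a module over a twisted group algebra of $\pi_1(Y)$.\newline

\noindent\textbf{Example 7.3: }\emph{Unprovable statements}\newline
Assume that ZFC is consistent. When $S_w$ is simply connected, ZFC proves it, by a finite computation. So the words for which ZFC proves that $S_w$ is not simply connected form a recursively enumerable subset of $\{w\neq1\}$. The latter set is not recursively enumerable. Hence there is a smooth projective surface over $\Qb$ whose simple connectivity can be neither proved nor refuted from its equations by a proof in ZFC that is correct about arithmetic: the surface is not simply connected, but ZFC does not prove this. In the same way, there is a plane curve over $\Qb$ whose group is non-abelian, although ZFC does not prove this.

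\end{document}
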